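\documentclass{amsart}
\usepackage{amssymb,array}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}

\def\B{\mathbb B}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\OK{\mathcal O_K}
\def\SU{\mathrm{SU}}
\def\PU{\mathrm{PU}}
\def\SL{\mathrm{SL}}
\def\Jac{\operatorname{Jac}}
\def\adeg{\widehat{\deg}\,}

\begin{document}

\title{Curves dominated by congruence ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the early 1980s, Livn\'e and Hirzebruch found quotients of the complex
$2$-ball that map onto curves of genus at least two. Their fundamental groups
thus have non-abelian free quotients. In real hyperbolic geometry, congruence
subgroups with such quotients exist in every dimension. We show that the
complex analogue is false. No congruence ball quotient of dimension at least
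$5$ maps onto a curve of genus at least two, and in dimensions $2$, $3$, $4$
the genus is at most $892$, $3$, $2$, respectively. We also show that all
Picard modular varieties together, over all imaginary quadratic fields and at
all levels, dominate only finitely many curves of genus at least two.
\end{abstract}
\maketitle

\section{Introduction}

One of the few compact quotients of the complex ball that can be written down
by equations is Hirzebruch's surface \cite{Hirzebruch}, the resolved Kummer
cover of exponent $5$ of the plane branched along the six lines through four
general points. It is uniformized by a congruence subgroup \cite{YamYos}, and
projection from one of the four points maps it onto the curve
$$
  x^5+y^5+z^5=0
$$
of genus $6$. Hence its fundamental group surjects onto a free group of rank
$6$. Other maps from ball quotients onto hyperbolic curves were found by
Livn\'e \cite{Livne} and by Deraux \cite{Deraux}, in dimensions $2$ and $3$.
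To our knowledge, no example is known in higher dimension. Koziarz and Mok
\cite{KoziarzMok} proved that such a map from a compact ball quotient is never
a submersion.

For real hyperbolic lattices, free quotients are plentiful. The Bianchi groups
\cite{GS} and the standard arithmetic lattices in $\mathrm{SO}(n,1)$
\cite{Lubotzky} all have congruence subgroups that surject onto non-abelian
free groups. Kazhdan \cite{Kazhdan} showed that congruence ball quotients with
positive first Betti number exist in every dimension. It is then natural to ask
whether sufficiently deep congruence covers of them fibre over curves of genus
at least two, and which curves occur. For the classical modular curves, the
second question is the subject of a finiteness conjecture of Baker,
Gonz\'alez-Jim\'enez, Gonz\'alez, and Poonen \cite{BGGP}. In this paper we
answer the first question in the negative, and we prove a finiteness theorem
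for Picard modular varieties in which the genus is allowed to vary.

We need some terminology. Let $F$ be a totally real field and let $G$ be a
simply connected, absolutely almost simple $F$-group such that $G(F\otimes\R)$
is the product of $\SU(n,1)$ and a compact group. We call a congruence subgroup
$\Gamma$ of $G(F)$ a \emph{congruence lattice} in $\SU(n,1)$, and
$X=\Gamma\backslash\B^n$ a \emph{congruence ball quotient}. If $n\ge2$, $F=\Q$,
and $G=\SU(V)$ for a Hermitian space $V$ over an imaginary quadratic field $k$,
we call $X$ a \emph{Picard modular variety} attached to $k$. A \emph{curve} is
smooth, projective, and connected. We say that $X$ \emph{dominates} a complex
curve $C$ if there is a nonconstant $\Gamma$-invariant holomorphic map
$\B^n\to C$.

\begin{Theorem}\label{theorem: genus}
Let $X$ be a congruence ball quotient of dimension $n\ge2$, compact or not.
Suppose that $X$ dominates a curve $C$ of genus $g\ge2$. Then $n\le4$, the
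hyperbolic diameter of $C$ is less than $8.19$, and $g$ is bounded as follows.
$$ \extrarowheight3pt
\begin{array}{c|ccc} \hline\hline
 n & 2 & 3 & 4 \\ \hline
 g\text{ is at most} & 892 & 3 & 2 \\ \hline\hline
\end{array}
$$
\end{Theorem}

\begin{Theorem}\label{theorem: finiteness}
Up to isomorphism, only finitely many complex curves of genus at least $2$ are
dominated by a Picard modular variety. Moreover, there are only finitely many
imaginary quadratic fields $k$ such that some Picard modular variety attached
to $k$ dominates a curve of genus at least $2$.
\end{Theorem}

In terms of the lattices themselves, we obtain the following.

\begin{Theorem}\label{theorem: groups}
Let $\Gamma$ be a congruence lattice in $\SU(n,1)$, $n\ge2$.
\begin{enumerate}
\item[(i)] If $n\ge5$, then $\Gamma$ has no non-abelian free quotient. If
$n=2$, $3$, $4$, then every free quotient of $\Gamma$ has rank at most $892$,
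$3$, $2$, respectively.
\item[(ii)] There is a finite set of imaginary quadratic fields, independent of
$n$ and $\Gamma$, such that $\Gamma$ has no non-abelian free quotient whenever
$\Gamma\backslash\B^n$ is a Picard modular variety attached to a field outside
this set.
\item[(iii)] If $n\ge17$ and $\Gamma$ is cocompact and torsion-free, then the
commutator subgroup of $\Gamma$ is finitely generated.
\end{enumerate}
\end{Theorem}

Part (iii) should be compared with the work of Stover \cite{Stover} and of
Llosa Isenrich and Py \cite{LP}, who construct homomorphisms from complex
hyperbolic lattices onto $\Z$ with finitely generated kernel. In the situation
of (iii), every homomorphism onto $\Z$ has this property.

The reason behind Theorem \ref{theorem: genus} is that a curve dominated by a
ball quotient inherits its spectral gap. The gap of a congruence ball quotient
grows linearly with $n$, by a theorem of Bergeron and Clozel, whereas that of a
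hyperbolic curve is bounded. Playing an automorphic lower bound for the first
eigenvalue against a conformal upper bound is the method by which Zograf
\cite{Zograf} and Abramovich \cite{Abramovich} estimated the genus and the
gonality of modular curves. For Theorem \ref{theorem: finiteness} we add a
height bound, obtained from $q$-expansions on a modular curve inside $X$.

\begin{Remark}
We do not decide whether genus $2$ actually occurs in dimension $4$, nor whether
Theorem \ref{theorem: finiteness} extends to compact quotients. Also, our
results concern congruence subgroups only. They do not exclude that an
arithmetic lattice in dimension $n\ge5$ has a non-congruence subgroup of finite
index with a non-abelian free quotient.
\end{Remark}

\begin{Remark}
The bounds in \cite{BC17} rest on the endoscopic classification of Arthur and
Mok. For groups defined by Hermitian forms over CM fields, the restriction
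principle of Burger and Sarnak \cite{BS} and the exponent $7/64$ for
$\mathrm{GL}_2$ \cite{BB} give the weaker bound
$\lambda_1\ge\frac{25}{64}(n-\frac{25}{64})$ without that classification. With
this input, our proofs still give Theorem \ref{theorem: finiteness}, and they
give Theorem \ref{theorem: genus} for these groups with $n\le10$ and larger
constants.
\end{Remark}

The paper is organized as follows. Sections \ref{subsection: ball} and
\ref{subsection: curve} collect the eigenvalue estimates that we need, and
Sections \ref{subsection: Picard} and \ref{subsection: heights} the arithmetic
facts. In Section \ref{subsection: main} we state two general inequalities, one
for eigenvalues and one for heights. They are proved in Section
\ref{section: main proof}. Theorems \ref{theorem: genus}--\ref{theorem: groups}
are deduced in Section \ref{section: proofs}.

\section{Eigenvalues and heights of dominated curves}

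\subsection{The first eigenvalue of a ball quotient}\label{subsection: ball}

We give $\B^n$ the invariant K\"ahler metric of holomorphic sectional curvature
$-1$, with K\"ahler form $\omega$ and volume form $dv=\omega^n/n!$. Thus $\B^1$
and every complex geodesic in $\B^n$ are hyperbolic planes of curvature $-1$.
We write $\mu$ for the area form of $\B^1$. For a quotient $X$ of $\B^n$ by a
lattice, put
\begin{equation}\label{equation: lambda}
  \lambda_1(X)=\inf_u\frac{\int_X|\nabla u|^2\,dv}
  {\min_{c\in\R}\int_X(u-c)^2\,dv},
\end{equation}
where $u$ runs over the nonconstant smooth invariant real functions on $\B^n$
with $u$ and $|\nabla u|$ in $L^2(X)$. This is the bottom of the spectrum of the
positive Laplacian $\Delta$ on the orthogonal complement of the constants.

\begin{Lemma}[Bergeron and Clozel \cite{BC05,BC17}]\label{lemma: BC}
Let $X$ be a congruence ball quotient of dimension $n$ by a torsion-free group.
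Then
$$
  \lambda_1(X)\ge\frac{21}{25}\quad\text{if }n=2,\qquad
  \lambda_1(X)\ge n-1\quad\text{if }n\ge3.
$$
\end{Lemma}

When the holomorphic sectional curvature is normalized to be $-4$, these bounds
read $84/25$ and $4(n-1)$. The paper \cite{BC17} covers quotients of finite
volume. The continuous spectrum, if there is any, lies in $[n^2/4,\infty)$ and
does not affect the bounds.

\subsection{The first eigenvalue of a hyperbolic curve}\label{subsection: curve}

Part (i) of the next lemma is the inequality of P.~Yang and Yau \cite{YangYau},
and part (ii) is a form of Cheng's inequality \cite{Cheng}. We give the
arguments because we need strictness in (i) and explicit constants in (ii).

\begin{Lemma}\label{lemma: curve}
Let $\Sigma$ be a cocompact Fuchsian group, and suppose that
$C=\Sigma\backslash\B^1$ has genus $g\ge1$ and area $A$.
\begin{enumerate}
\item[(i)] We have $\lambda_1(C)<8\pi\lfloor(g+3)/2\rfloor/A$.
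\item[(ii)] If $\Sigma$ is torsion-free and $C$ has diameter $d$, then
$\lambda_1(C)\le1/4+4\pi^2/d^2$.
\item[(iii)] If $\Sigma$ is torsion-free and $\lambda_1(C)\ge21/25$, then
$d<8.19$, $g\le892$, and every closed geodesic of $C$ has length greater than
$10^{-3}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) There is a holomorphic map $x$ from $C$ to the unit sphere in $\R^3$ of
degree $\gamma$ with $2\le\gamma\le\lfloor(g+3)/2\rfloor$. By Hersch's lemma,
after composing with a M\"obius transformation we have $\int_Cx\,\mu=0$.
Applying \eqref{equation: lambda} to the three coordinates of $x$ and adding,
we get
$$
  \lambda_1(C)A\le\int_C|\nabla x|^2\mu=8\pi\gamma.
$$
Equality would give $\Delta x=\lambda_1(C)x$. Since $|x|=1$, it would follow
that $|\nabla x|^2=x\cdot\Delta x=\lambda_1(C)>0$ everywhere. This is impossible
at a ramification point of $x$.

(ii) By \cite{Cheng}, $\lambda_1(C)$ is at most the first Dirichlet eigenvalue
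of a hyperbolic disc of radius $R=d/2$. Take the radial function
$u=w/\sqrt{\sinh r}$ with $w=\sin(\pi r/R)$. Integration by parts gives
$$
  \int_0^Ru'^2\sinh r\,dr
  =\int_0^R\left(w'^2+\frac{w^2}4-\frac{w^2}{4\sinh^2r}\right)dr
  \le\left(\frac{\pi^2}{R^2}+\frac14\right)\int_0^Ru^2\sinh r\,dr.
$$

(iii) By (ii), $d\le2\pi/\sqrt{0.59}=8.1800\ldots$, so that $\cosh d<1785$. A
disc of radius $d$ maps onto $C$. Hence $4\pi(g-1)\le2\pi(\cosh d-1)$, which
gives $g\le892$. A shortest closed geodesic, of length $\ell$, is simple. By the
collar theorem \cite[Chapter 4]{Buser}, it has an embedded collar whose
half-width $t$ satisfies $\sinh t\,\sinh(\ell/2)=1$. Since $t\le d$, we have
$\sinh(\ell/2)>1/1785$, and so $\ell>10^{-3}$.
\end{proof}

\subsection{Picard modular varieties}\label{subsection: Picard}

Let $X(N)$ be the compact modular curve of full level $N$. We will use the
standard fact that a holomorphic map from a smooth quasi-projective variety to a
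curve of genus at least $2$ extends to any smooth compactification with normal
crossings boundary. In particular, such a map is algebraic.

\begin{Lemma}\label{lemma: Picard}
Let $C$ be a curve of genus $g\ge2$ dominated by a Picard modular variety
attached to $k$.
\begin{enumerate}
\item[(i)] For some $N\ge3$ there is a nonconstant morphism $X(N)\to C$. The
curve $C$ and this morphism can be defined over $\overline\Q$.
\item[(ii)] Every Galois conjugate of $C$ is dominated by a Picard modular
surface.
\item[(iii)] As an unpolarized abelian variety, $\Jac(C)$ is isomorphic to a
product of elliptic curves with complex multiplication by orders of $k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\Gamma\subset\SU(V)(\Q)$ and $f:\B^n\to C$ be the given group and map. An
indefinite Hermitian form over $k$ in at least three variables is isotropic.
Thus there are $k$-subspaces $V_1\subset V_2\subset V$ such that $V_1$ is a
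hyperbolic plane and $V_2$ has signature $(2,1)$. They define sub-balls
$\B^1\subset\B^2\subset\B^n$. The group $\SU(n,1)$ is transitive on complex
geodesics, so the set of $\alpha\in\SU(n,1)$ for which $f$ is nonconstant on
$\alpha\B^1$ is open and nonempty. By real approximation, it contains an element
of $\SU(V)(\Q)$. Translating $V_1$ and $V_2$ by this element, we may assume that
$f$ is nonconstant on $\B^1$, and hence on $\B^2$.

The group $\SU(V_1)$ is isomorphic to $\SL_2$ over $\Q$, and $\Gamma$ meets it
in a congruence subgroup. This gives the morphism $X(N)\to C$. By the theorem of
de Franchis and Severi, the quotients of $X(N)$ of genus at least $2$ are finite
in number, and so they descend to $\overline\Q$ together with the quotient maps.
This proves (i).

Likewise, $\Gamma$ contains a principal congruence subgroup $\Gamma_2$ of
$\SU(V_2)(\Q)$, which we may take to be neat and of level at least $3$. The
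surface $S=\Gamma_2\backslash\B^2$ dominates $C$. It is a connected component of
a Shimura variety for $\mathrm{GU}(V_2)$. This Shimura variety has a canonical
model over $k$, and all its components are Picard modular surfaces. For
$\sigma\in\mathrm{Aut}(\C)$, the surface $S^\sigma$ is therefore one of these
components or the complex conjugate of one. In both cases it is a Picard modular
surface, and it dominates $C^\sigma$. This proves (ii).

Finally, $\Jac(C)$ is a quotient of the Albanese variety of a smooth
compactification of $S$. By the theorem of Murty and Ramakrishnan \cite{MR}, the
first \'etale cohomology of the compactified Shimura variety is a sum of Galois
characters attached to algebraic Hecke characters of $k$. Their infinity types
are $(1,0)$ and $(0,1)$. On an open subgroup they thus agree with the two
characters of an elliptic curve $E$ with complex multiplication by $k$. By
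Faltings's isogeny theorem \cite{Faltings}, $\Jac(C)$ is isogenous to $E^g$. A
complex abelian variety isogenous to a power of a CM elliptic curve is
isomorphic to a product of elliptic curves \cite{Lange}, and (iii) follows.
\end{proof}

\subsection{Faltings heights}\label{subsection: heights}

Let $C$ be a curve of genus $g\ge2$ with semistable reduction over a number
field $K$, and let $\mathcal C$ be its minimal regular model over $\OK$. Put
$W=H^0(\mathcal C,\omega_{\mathcal C/\OK})$. For each embedding
$\sigma:K\to\C$, give $W\otimes_\sigma\C$ the norm
\begin{equation}\label{equation: norm}
  \|\eta\|_\sigma^2=\frac i2\int_{C^\sigma}\eta\wedge\overline\eta.
\end{equation}
Then $h(C)=\adeg(\det W)/[K:\Q]$ is the stable Faltings height of $\Jac(C)$.

\begin{Lemma}\label{lemma: Northcott}
For given $g\ge2$ and $H$, there are only finitely many curves $C$ of genus $g$
over $\overline\Q$ such that $h(C)\le H$ and $\Jac(C)$ is isomorphic to a
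product of CM elliptic curves.
\end{Lemma}

\begin{proof}
The stable Faltings height is additive on products and bounded below on elliptic
curves. Hence each factor has bounded Faltings height, and so its $j$-invariant
has bounded Weil height. The height of a singular modulus of discriminant $D$ is
at least $c_1\log|D|-c_2$ for absolute constants $c_1>0$ and $c_2$ (see
\cite{Habegger}). Thus there are finitely many possibilities for $\Jac(C)$. An
abelian variety has only finitely many principal polarizations up to isomorphism
\cite{NN}, and Torelli's theorem completes the proof.
\end{proof}

\subsection{The main inequalities}\label{subsection: main}

Part (i) of the following theorem holds for arbitrary lattices, arithmetic or
not.

\begin{Theorem}\label{theorem: main}
\leavevmode
\begin{enumerate}
\item[(i)] Let $\Gamma$ be a torsion-free lattice in $\PU(n,1)$ and $\Sigma$ a
cocompact Fuchsian group. Suppose that there is a nonconstant holomorphic map
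$f:\B^n\to\B^1$, equivariant for a homomorphism $\Gamma\to\Sigma$. Then
\begin{equation}\label{equation: main 1}
  \lambda_1(\Gamma\backslash\B^n)\le\lambda_1(\Sigma\backslash\B^1).
\end{equation}
\item[(ii)] Let $f:X(N)\to C$, $N\ge3$, be a nonconstant morphism over
$\overline\Q$ to a curve of genus $g\ge2$. Suppose that every closed geodesic on
every Galois conjugate of $C$ has length at least $s$, where $0<s\le1$. Then
\begin{equation}\label{equation: main 2}
  h(C)\le g^2\log\frac5s+\frac g2\log g.
\end{equation}
\end{enumerate}
\end{Theorem}

The point of \eqref{equation: main 2} is that it does not involve $N$. We claim
no originality for the idea behind it. The use of $q$-expansions to control
quotients of modular curves goes back to \cite{BGGP}. The comparison of the
formal disc $\OK[[q]]$ with the complex unit disc at the cusp belongs to the
theory of Bost and Charles \cite{BostCharles}, who, as far as we recall, have
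also announced an application to the conjecture of \cite{BGGP}. We give a full
proof of the form that we need.

\section{Proof of the main inequalities (Theorem \ref{theorem: main})}
\label{section: main proof}

We begin with (i). Write $X=\Gamma\backslash\B^n$ and $C=\Sigma\backslash\B^1$.
At each point, $df$ is a complex linear map to a Hermitian line. Let $e$ be the
square of its operator norm, which is a smooth function on $X$. Choose unitary
coordinates on the tangent spaces in which $df$ is
$(z_1,\ldots,z_n)\mapsto\sqrt e\,z_1$. We see that
\begin{equation}\label{equation: e}
  f^\ast\mu\wedge\frac{\omega^{n-1}}{(n-1)!}=e\,dv,\qquad
  |\nabla(u\circ f)|^2=e\cdot(|\nabla u|^2\circ f)
\end{equation}
for every smooth real function $u$ on $\B^1$. The Schwarz--Pick lemma, applied
to the complex geodesic tangent to the $z_1$-axis, gives
\begin{equation}\label{equation: Schwarz}
  0\le e\le1.
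\end{equation}

Put $\kappa=\int_Xe\,dv\big/\int_C\mu$. This number is finite by
\eqref{equation: Schwarz}, and positive because $f$ is nonconstant. We claim
that
\begin{equation}\label{equation: push}
  \int_X(\varphi\circ f)\,e\,dv=\kappa\int_C\varphi\,\mu
\end{equation}
for every smooth $\Sigma$-invariant function $\varphi$ on $\B^1$.

The claim holds for constants, so we may assume that $\int_C\varphi\,\mu=0$.
Then $\varphi\mu=d\xi$ for a smooth $\Sigma$-invariant $1$-form $\xi$. (If
$\Sigma$ has torsion, solve this equation on the quotient by a torsion-free
normal subgroup of finite index and average.) Since $C$ is compact, $\xi$ is
bounded. By \eqref{equation: e} and \eqref{equation: Schwarz}, the form
$$
  \beta=f^\ast\xi\wedge\frac{\omega^{n-1}}{(n-1)!}
$$
on $X$ is bounded and satisfies $d\beta=(\varphi\circ f)\,e\,dv$. As $X$ is
complete, there are compactly supported smooth functions $0\le\chi_j\le1$ with
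$\chi_j\to1$ pointwise and $\sup|d\chi_j|\to0$. Since $X$ has finite volume,
Stokes's theorem gives
$$
  \int_Xd\beta=\lim_{j\to\infty}\int_X\chi_j\,d\beta
  =-\lim_{j\to\infty}\int_Xd\chi_j\wedge\beta=0.
$$
This proves \eqref{equation: push}.

Now let $u$ be a real eigenfunction on $C$ with eigenvalue $\lambda_1(C)$,
normalized by $\int_Cu^2\mu=1$. It has mean zero. The function $u\circ f$ and
its gradient are bounded, and so they lie in $L^2(X)$. By \eqref{equation: e}
and \eqref{equation: push},
$$
  \int_X|\nabla(u\circ f)|^2dv=\kappa\int_C|\nabla u|^2\mu=\kappa\lambda_1(C).
$$
On the other hand, for every real $c$, \eqref{equation: Schwarz} and
\eqref{equation: push} give
$$
  \int_X(u\circ f-c)^2dv\ge\int_X(u\circ f-c)^2e\,dv
  =\kappa\int_C(u-c)^2\mu\ge\kappa.
$$
Substituting these into \eqref{equation: lambda}, we obtain
\eqref{equation: main 1}.

\medskip
We turn to (ii). Let $q=e^{2\pi i\tau/N}$ and $\zeta_N=e^{2\pi i/N}$. The curve
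$X(N)$ has a model over $\Z[\zeta_N]$ that is smooth along the cusp $\infty$,
with completion $\Z[\zeta_N][[q]]$ there \cite[Chapter 10]{KatzMazur}. Its
function field consists of the modular functions of level $N$ whose
$q$-coefficients lie in $\Q(\zeta_N)$, and this field is stable under Galois
conjugation of the coefficients.

Choose a number field $K\ni\zeta_N$ over which $C$ and $f$ are defined and $C$
has semistable reduction. Let $\mathcal C$ and $W$ be as in Section
\ref{subsection: heights}, and let $\mathcal Y$ be the smooth locus of the above
model after base change to $\OK$. By a theorem of Liu and Tong \cite{LiuTong},
the smooth locus $\mathcal C^{\mathrm{sm}}$ of the minimal regular model of a
curve of positive genus is a N\'eron model. That is, every morphism to $C$ from
the generic fibre of a smooth $\OK$-scheme extends to a morphism from that
scheme to $\mathcal C^{\mathrm{sm}}$. Thus $f$ extends to
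$\mathcal Y\to\mathcal C^{\mathrm{sm}}$.

Let $P$ be the section $f(\infty)$, let $I$ be its ideal in the formal
completion of $\mathcal C^{\mathrm{sm}}$ along $P$, and put
$M=I/I^2=P^\ast\omega_{\mathcal C/\OK}$. Let $r$ be the ramification index of
$f$ at $\infty$ on the generic fibre. Then
$$
  f^\ast I\subset q^rK[[q]]\cap\OK[[q]]=q^r\OK[[q]].
$$
Taking the coefficient of $q^r$ therefore defines a nonzero $\OK$-linear map
$\theta:M\to\OK$.

Let $m_1<\cdots<m_g$ be the Weierstrass gaps of $C$ at $P$, so that the numbers
$m_i-1$ are the orders of vanishing of the holomorphic differentials at $P$. By
Clifford's theorem $m_i\le2i-1$, and hence
\begin{equation}\label{equation: gaps}
  m_1+\cdots+m_g\le g^2.
\end{equation}
Let $W_i\subset W$ be the saturated submodule of differentials that vanish to
order at least $m_i-1$ at $P$ on the generic fibre, and put $W_{g+1}=0$. Since
$P$ lies in the smooth locus, the leading term of an element of $W_i$ belongs to
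$M^{\otimes m_i}$. Composing with $\theta^{\otimes m_i}$, we get nonzero
$\OK$-linear maps
$$
  \theta_i:W_i/W_{i+1}\longrightarrow\OK,\qquad i=1,\ldots,g.
$$
Give the invertible modules $W_i/W_{i+1}$ the subquotient norms induced by
\eqref{equation: norm}. Their arithmetic degrees add up to $\adeg(\det W)$. The
image of $\theta_i$ is a nonzero integral ideal, so
$\adeg(W_i/W_{i+1})\le\sum_\sigma\log\|\theta_i\|_\sigma$. Therefore
\begin{equation}\label{equation: slope}
  h(C)\le\frac1{[K:\Q]}\sum_{\sigma:K\to\C}\sum_{i=1}^g\log\|\theta_i\|_\sigma.
\end{equation}

It remains to estimate the operator norms. Fix $\sigma$. Conjugating
$q$-expansions by $\sigma$ turns $f$ into a morphism $X(N)\to C^\sigma$, and
hence into a holomorphic map from the disc $|q|<1$ to $C^\sigma$. Let
$p:\B^1\to C^\sigma$ be a universal covering with $p(0)=P^\sigma$, and let $z$
be the coordinate on $\B^1$. Our map lifts to a holomorphic self-map
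$$
  z=bq^r+\cdots
$$
of the unit disc, and Cauchy's inequality gives $|b|\le1$. If
$\eta\in W_i\otimes_\sigma\C$ and $p^\ast\eta=(az^{m_i-1}+\cdots)\,dz$, then
$\theta_i(\eta)=ab^{m_i}$. Thus $|\theta_i(\eta)|\le|a|$.

By hypothesis, $p$ is injective on the open hyperbolic disc of radius $s/2$
about $0$, which is the disc $|z|<\tanh(s/4)$. As $s\le1$, we have
$\tanh(s/4)\ge s/5$. Integrating over $|z|<s/5$, we find
$$
  \|\eta\|_\sigma^2\ge\frac\pi{m_i}\,|a|^2\left(\frac s5\right)^{2m_i}.
$$
Since $m_i/\pi\le g$, it follows that
$\|\theta_i\|_\sigma\le\sqrt g\,(5/s)^{m_i}$. Together with
\eqref{equation: gaps} and \eqref{equation: slope}, this proves
\eqref{equation: main 2}. \qed

\section{Proof of Theorems \ref{theorem: genus}--\ref{theorem: groups}}
\label{section: proofs}

\begin{proof}[Proof of Theorem \ref{theorem: genus}]
Passing to a congruence subgroup of finite index, we may assume that $\Gamma$ is
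neat. Write $C=\Sigma\backslash\B^1$ with $\Sigma$ torsion-free. Since $\B^n$ is
simply connected, the map $\B^n\to C$ lifts to a holomorphic map $\B^n\to\B^1$,
equivariant for a homomorphism $\Gamma\to\Sigma$. By Lemma \ref{lemma: BC} and
\eqref{equation: main 1},
\begin{equation}\label{equation: gap}
  \lambda_1(C)\ge\frac{21}{25}\quad\text{for all }n\ge2,\qquad
  \lambda_1(C)\ge n-1\quad\text{for }n\ge3.
\end{equation}
The first bound and Lemma \ref{lemma: curve}(iii) give the estimate for the
diameter and $g\le892$. Since $C$ has area $4\pi(g-1)$, Lemma
\ref{lemma: curve}(i) gives
$$
  \lambda_1(C)<\frac2{g-1}\left\lfloor\frac{g+3}2\right\rfloor\le
  \begin{cases}4,&\text{if }g=2,\\ 3,&\text{if }g=3,\\ 2,&\text{if }g\ge4.
  \end{cases}
$$
Comparing this with the second bound in \eqref{equation: gap}, we see that
$g\le3$ when $n=3$, that $g=2$ when $n=4$, and that $n\ge5$ is impossible.
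\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: finiteness}]
Let $C$ be a curve of genus $g\ge2$ dominated by a Picard modular variety
attached to $k$. By Theorem \ref{theorem: genus}, $g\le892$. By Lemma
\ref{lemma: Picard}(i), $C$ is the image of some $X(N)$ over $\overline\Q$. By
Lemma \ref{lemma: Picard}(ii) and \eqref{equation: gap}, every Galois conjugate
of $C$ has first eigenvalue at least $21/25$. Lemma \ref{lemma: curve}(iii)
then allows us to take $s=10^{-3}$ in \eqref{equation: main 2}, and we get
$$
  h(C)\le g^2\log5000+\frac g2\log g.
$$
Thus the genus and the height of $C$ are bounded by absolute constants. By Lemma
\ref{lemma: Picard}(iii) and Lemma \ref{lemma: Northcott}, $C$ belongs to a
finite set. The field $k$ is the endomorphism algebra of any elliptic factor of
$\Jac(C)$, so it also belongs to a finite set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: groups}]
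Suppose that $\Gamma$ surjects onto the free group $F_r$ of rank $r\ge2$. A
subgroup of finite index in $F_r$ is free of rank at least $r$. We may therefore
replace $\Gamma$ by a neat congruence subgroup. Put $X=\Gamma\backslash\B^n$.
Let $\overline X=X$ if $X$ is compact, and let $\overline X$ be its smooth
projective toroidal compactification otherwise.

In the noncompact case, the kernel of $\Gamma\to\pi_1(\overline X)$ is normally
generated by the centres of the cusp groups. A cusp group is a lattice in a
Heisenberg group. It is nilpotent, so its image in $F_r$ is cyclic. Each of its
central elements has a nonzero power in its commutator subgroup. Such an element
thus maps to an element of finite order in $F_r$, that is, to the identity.
Hence in both cases $\pi_1(\overline X)$ surjects onto $F_r$.

Since $H^2(F_r,\C)=0$, the pullback of $H^1(F_r,\C)$ is an $r$-dimensional
subspace of $H^1(\overline X,\C)$ on which the cup product vanishes. By
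Catanese's isotropic subspace theorem \cite{Catanese}, a compact K\"ahler
manifold having such a subspace with $r\ge2$ maps holomorphically onto a curve
of genus at least $r$. Parts (i) and (ii) now follow from Theorems
\ref{theorem: genus} and \ref{theorem: finiteness}.

For (iii) we use the theorem of Delzant \cite{Delzant}: if the commutator
subgroup of the fundamental group of a compact K\"ahler manifold is not finitely
generated, then the manifold fibres over a compact hyperbolic orbifold
$C=\Sigma\backslash\B^1$ of genus at least $1$. Suppose that
$X=\Gamma\backslash\B^n$ has such a fibration and $n\ge17$. By Theorem
\ref{theorem: genus}, the genus of $C$ is $1$. Then $C$ has at least one cone
point, so its area is at least $\pi$. The fibration lifts to an equivariant
holomorphic map $\B^n\to\B^1$. By Lemma \ref{lemma: BC},
\eqref{equation: main 1}, and Lemma \ref{lemma: curve}(i),
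$$
  n-1\le\lambda_1(X)\le\lambda_1(C)<16,
$$
a contradiction. This proves (iii).
\end{proof}

\end{document}
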